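\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\px}{\partial_x}
\renewcommand{\Re}{\operatorname{Re}}

\title[The fifth-order KdV equation in $H^{-1/4}$]{Sharp well-posedness for the fifth-order KdV equation with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the initial value problem for
\[
\partial_tu-\alpha\px^5u=c_1\px u\,\px^2u+c_2\px(u\px^2u)+c_3\px(u^3)
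\]
on the line, with $u$ real-valued. For all real coefficients with $\alpha\ne0$, we show that it is locally well-posed in $H^s(\R)$ for $s\ge-\frac14$. When $c_1=c_2$, it is therefore globally well-posed in $L^2(\R)$. The exponent $-\frac14$ cannot be lowered: if $c_1=c_2=0$, $\alpha c_3<0$ and $s<-\frac14$, the flow has no continuous extension to any nonempty open subset of $H^s(\R)$, even with values in the space of distributions.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the initial value problem (IVP) for the fifth-order Korteweg--de Vries equation
\begin{equation}\label{5KdV}
\left\{\begin{array}{l}
\partial_tu-\alpha\px^5u=c_1\px u\,\px^2u+c_2\px(u\px^2u)+c_3\px(u^3),\\
u(\cdot,0)=u_0.
\end{array}\right.
\end{equation}
The unknown $u$ is a real function of $(x,t)\in\R^2$, the coefficients are real, and $\alpha\neq0$. Equations of this type are higher-order models for long water waves \cite{Ol} and for the interaction of long and short waves \cite{Be}. If $c_1=c_2$, the equation is Hamiltonian and conserves the $L^2$ norm. This case includes the second equation of the KdV hierarchy, which is completely integrable, and the modified Kawahara equation $c_1=c_2=0$. For all coefficients, the equation is invariant under $(x,t)\mapsto(-x,-t)$ and under the scaling
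\begin{equation}\label{scaling}
u_\lambda(x,t)=\lambda^2u(\lambda x,\lambda^5t).
\end{equation}
We therefore consider positive times only.

For general coefficients, local well-posedness in $H^s(\R)$ was obtained by Ponce \cite{Po} for $s\ge4$ and by Kwon \cite{Kw} for $s>\frac52$. Kenig and Pilod \cite{KP} and, independently, Guo, Kwak and Kwon \cite{GKK} reached $s\ge2$ with short-time Bourgain spaces. To our knowledge this has remained the best result on the line. On the torus, Shin \cite{Sh} obtained the range $s>\frac12$. More is known for special coefficients. The equation of the KdV hierarchy is globally well-posed in $L^2(\R)$, by Killip and Vi\c san \cite{KV}, and in $H^{-1}(\R)$, by Bringmann, Killip and Vi\c san \cite{BKV}. Both proofs rest on integrability. Chen, Li, Miao and Wu \cite{CLMW} solved the modified Kawahara equation for $s\ge-\frac14$.

When $c_2\ne0$, the flow map is not $C^2$ on any $H^s(\R)$ \cite{Pi}, because high frequencies interact strongly with very low ones. Iteration becomes possible in spaces which restrict the low frequencies. Kato \cite{Ka} treated the norms $\|\langle\xi\rangle^{s-a}|\xi|^a\widehat u_0\|_{L^2}$ with $-\frac32<a\le-\frac14$, down to $s=-\frac14$ when $a>-\frac78$. He also showed that, for generic coefficients, the flow is not $C^3$ when $s<-\frac14$. Gr\"unrock \cite{Gr} and Carneiro \cite{Ca} worked with $\langle\xi\rangle^s\widehat u_0\in L^p$, where $p\ge4$.

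Our first result concerns the usual Sobolev spaces.

\begin{theorem}\label{main}
Let $s\ge-\frac14$, $\varrho>0$ and $T=c(1+\varrho)^{-4}$, where $c>0$ is a small constant depending on $s$ and on the coefficients. For each $u_0\in H^s(\R)$ with $\|u_0\|_{H^{-1/4}}\le\varrho$, the IVP \eqref{5KdV} has exactly one solution in
\begin{equation}\label{class}
C([0,T];H^s(\R))\cap X^s(T).
\end{equation}
The map $u_0\mapsto u$ is continuous from this subset of $H^s(\R)$ into \eqref{class}.
\end{theorem}

\begin{remark}
The space $X^s(T)$ is defined in Subsection \ref{spaces}. For its elements, \eqref{5KdV} makes sense in distributions.
\end{remark}

The time $T$ depends on the data only through the $H^{-1/4}$ norm. Conservation of the $L^2$ norm thus gives the following.

\begin{corollary}\label{global}
If $c_1=c_2$, the IVP \eqref{5KdV} is globally well-posed in $H^s(\R)$ for all $s\ge0$.
\end{corollary}

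A flow which is not smooth may well be continuous, as \cite{BKV} illustrates. Kato's negative result therefore does not decide whether Theorem \ref{main} is optimal. Our second theorem shows that it is.

\begin{theorem}\label{ill}
Let $c_1=c_2=0$, $\alpha c_3<0$, $s<-\frac14$ and $T>0$. For every $u_0$ in a dense subset of $H^s(\R)$, there are two sequences $f_j^\pm\in C_c^\infty(\R)$, both converging to $u_0$ in $H^s(\R)$, and a function $\varphi\in C_c^\infty(\R\times(0,T))$, such that the corresponding smooth solutions satisfy
\[
\inf_j\iint(u_j^+-u_j^-)\varphi\,dx\,dt>0.
\]
\end{theorem}

\begin{remark}
Thus \eqref{5KdV} is locally well-posed in $H^s(\R)$ for all choices of coefficients if and only if $s\ge-\frac14$. Particular equations can do better, and in the integrable case \cite{BKV} goes further than Theorem \ref{main}. We do not determine the threshold of each individual equation.
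\end{remark}

Let us describe the proofs. For Theorem \ref{main}, we write $u=g+\px w$, where $g$ is the low-frequency part of the \emph{initial datum}. The term $c_2g\px^3u$ is moved into the linear operator, which we treat with a frequency-dependent phase correction. This idea comes from the work of Ionescu and Kenig \cite{IK} and of Herr, Ionescu, Kenig and Koch \cite{HIKK} on Benjamin--Ono equations, following Tao \cite{Ta}. The other quadratic terms are removed by a normal form \cite{Sha}; a gauge and a normal form are also combined in \cite{IT}. The resulting cubic equation is handled with smoothing and maximal estimates, as in the work of Kenig, Ponce and Vega on mKdV \cite{KPV2}. The new point is that local smoothing bounds the low frequencies of $w$ in $L^{8/3}_xL^\infty_T$, and that this is exactly enough when $s=-\frac14$.

For Theorem \ref{ill}, we start from two data with a tiny difference. We build two new data with a much smaller difference, whose solutions reproduce the first pair after a short time. This takes three steps.
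\begin{enumerate}
\item A distant wave train, small in $H^s$ because $s<-\frac14$, amplifies the new difference by modulational instability \cite{BF}.
\item A weak wave of much higher frequency, the \emph{probe}, crosses the train. Its phase records $\int u^4dx$, which is not conserved.
\item The probe meets two other weak waves at the origin. A resonance turns its phase shift into the prescribed low-frequency difference.
\end{enumerate}
We then iterate. Step (1) uses the Schr\"odinger approximation, as in \cite{CCT}, and Grenier's high-order expansions \cite{Gre}. The resonant creation of a zero mode was used to prove instability in \cite{CDS}. The picture of errors coming down from infinite frequency in finite time is due to Lorenz \cite{Lo}, and Coiculescu and Palasek \cite{CP} used a lacunary cascade to prove non-uniqueness for the Navier--Stokes equations.

Section 2 contains the function spaces and the linear theory, and Section 3 the multilinear estimates. Theorem \ref{main} is proved in Section 4. The approximate solutions behind Theorem \ref{ill} are built in Section 5, their stability is studied in Section 6, and the proof is completed in Section 7.

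\section{Notation, function spaces and linear estimates}

\subsection{Notation}
After rescaling $t$, and reflecting $x$ if necessary, we have $\alpha=1$. Set $D=-i\px$ and $\cL=\partial_t-\px^5$. Fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For dyadic $N\ge1$, let $P_{\le N}=\chi(D/N)$. Put $P_1=P_{\le1}$ and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. In Sections 2--4 we write $u_N=P_Nu$. The subscript $T$ in a mixed norm refers to the interval $[0,T]$.

By a \emph{product} of several functions we mean an average of products of their spatial translates, against a complex measure of total variation $O(1)$. Products obey H\"older's inequality in all mixed norms.

\subsection{Function spaces}\label{spaces}
Define
\begin{align*}
\|z\|_{S_N}&=\|z\|_{L^\infty_TL^2_x}+N^2\|z\|_{L^\infty_xL^2_T}+N^{-\frac14}\|z\|_{L^4_xL^\infty_T}+N^{-\frac54}\|z\|_{L^2_xL^\infty_T},\\
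\|G\|_{S_N'}&=\inf_{G=G_1+G_2+G_3}\big(\|G_1\|_{L^1_TL^2_x}+N^{-2}\|G_2\|_{L^1_xL^2_T}+N^{\frac54}\|G_3\|_{L^2_xL^1_T}\big),\\
\|u\|_{X^s(T)}^2&=\sum_NN^{2s}\|u_N\|_{S_N}^2.
\end{align*}
If $u\in X^{-1/4}(T)$, then $u,\px u\in L^\infty_xL^2_T$. Bernstein's inequality and interpolation also give $u\in L^\infty_xL^3_T$. Since $u\px^2u=\px(u\px u)-(\px u)^2$, the nonlinearity is continuous from $X^{-1/4}(T)$ to distributions. Smooth solutions belong to every $X^s(T)$, because $\sup_t|z|\le|z(0)|+\int_0^T|\partial_tz|\,dt$.

\subsection{Linear estimates}
In this subsection $T\le1$, and $g=g(x)$ is real, with $\widehat g$ supported in $[-2,2]$ and $\|g\|_{L^2}\le\delta_0$. Here $\delta_0$ is a small absolute constant.

\begin{proposition}\label{linear}
Let $z\in C([0,T];L^2)\cap S_N$ have spatial spectrum in that of $P_N$. If $\cL z=g\px^3z+G$, then
\[
\|z\|_{S_N}\lesssim\|z(0)\|_{L^2}+\|G\|_{S_N'}.
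\]
\end{proposition}

The proof uses a parametrix. For $N\ge2$ and $a\in C_c^\infty(\{\frac14<|\xi|<4\})$, let $K_a(t)$ be the operator with kernel
\[
K_a(t,x,y)=\frac1{2\pi}\int e^{i\phi}a(\xi/N)\,d\xi,\qquad\phi=(x-y)\xi+t\xi^5+\frac1{5\xi}\int_y^xg.
\]

\begin{lemma}\label{param}
We have
\[
\|K_a(t)f\|_{S_N}\lesssim\|f\|_{L^2},\qquad\Big\|\int_0^tK_a(t-t')G(t')dt'\Big\|_{S_N}\lesssim\|G\|_{S_N'}.
\]
\end{lemma}

\begin{proof}
Note that $|\int_y^xg|\lesssim\delta_0|x-y|$. Unless $t$ and $y-x$ have the same sign and $|x-y|\sim N^4|t|$, integration by parts gives, for every $m$,
\begin{equation}\label{nonstat}
|K_a(t,x,y)|\lesssim_mN(1+N|x-y|+N^5|t|)^{-m}.
\end{equation}
In the remaining region $|\partial_\xi^2\phi|\gtrsim|x-y|/N$, and van der Corput's lemma applies. Hence
\[
\sup_{|t|\le1}|K_a(t,x,y)|\lesssim k(x-y),\qquad k(x)=N^{\frac12}|x|^{-\frac12}\langle x/N^4\rangle^{-2}.
\]
Moreover $\|k\|_{L^1}\lesssim N^{5/2}$ and $\|k\|_{L^{4/3}}\lesssim N^{3/2}$.

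Put $W_a(t)f(x)=\int e^{i\phi}|_{y=0}\,a(\xi/N)f(\xi)d\xi$. Then $W_a:L^2\to S_N$ is bounded. Indeed, the $L^\infty_xL^2_T$ bound is Plancherel's theorem in $t$. The other three follow by $TT^*$, using respectively \eqref{nonstat} at $t=0$, the Hardy--Littlewood--Sobolev inequality, and the bound on $\|k\|_{L^1}$. If $a'=1$ on the support of $a$, then $2\pi K_a(t-t')=W_a(t)W_{a'}(t')^*$. This proves the first estimate, and the second one with $\int_0^T$ in place of $\int_0^t$.

We turn to the retarded integral. For $G\in L^1_TL^2_x$, use Minkowski's inequality. For $G\in L^1_xL^2_T$, the same inequality in $y$ reduces matters to a source $\delta_y(x)f(t)$. Replace $\mathbf 1_{t'<t}$ by $\mathbf 1_{x<y}$. The new operator is the unretarded one followed by a spatial cutoff. The kernel of the error satisfies \eqref{nonstat}. For fixed $x$, its contribution is thus at most $\langle N(x-y)\rangle^{-2}\|f\|_{L^2}$ times $N^{-4}$ in $L^2_T$, and times $N^{-3/2}$ in $L^\infty_T$. Its $S_N$ norm is $O(N^{-2}\|f\|_{L^2})$, as required.

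Finally let $G\in L^2_xL^1_T$. The $L^\infty_TL^2_x$ bound follows from the unretarded one applied to $\mathbf 1_{[0,t]}G$. The $L^\infty_xL^2_T$ bound is dual to the bound $L^1_xL^2_T\to L^2_xL^\infty_T$ for $\int_t^T$, which we have just obtained. The two maximal bounds follow from Young's inequality with $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
If $N=1$, the kernel of $P_{\le2}e^{t\px^5}$ is $O(\langle x\rangle^{-2})$ for $|t|\le1$. This gives the result for $g=0$, and $g\px^3z$ is a small perturbation.

Let $N\ge2$, and take $a=1$ on $\frac12\le|\xi|\le2$. By the choice of $\phi$, the terms of order $5$ and $3$ in $\xi$ cancel in
\[
-\partial_te^{i\phi}-\partial_y^5e^{i\phi}-\partial_y^3(g(y)e^{i\phi})=e^{i\phi}\sum_{j=-5}^2\xi^jg_j(y).
\]
Each $g_j$ is a polynomial in $g$ and its derivatives without constant term, so $\|g_j\|_{L^2}\lesssim\delta_0$. Testing the equation against $K_a(t-t',x,y)$ gives
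\[
K_a(0)z(t)=K_a(t)z(0)+\int_0^tK_a(t-t')G\,dt'+\sum_jN^j\int_0^tK_{\xi^ja}(t-t')(g_jz)\,dt'.
\]
Here $N^2\|g_jz\|_{L^2_{x,T}}\lesssim\delta_0\|z\|_{S_N}$. Next, replace $g$ by $\vartheta g$ in $K_a(0)$, differentiate in $\vartheta\in[0,1]$, and use \eqref{nonstat}. This shows that the kernel of $K_a(0)-a(D/N)$ is $O(\delta_0N\langle N(x-y)\rangle^{-2})$. Hence $\|K_a(0)z-z\|_{S_N}\lesssim\delta_0\|z\|_{S_N}$. We conclude by Lemma \ref{param}, absorbing the small terms.
\end{proof}

\section{Multilinear estimates}

The equation reads $\cL u=\px F$, where
\[
F=\cQ(u,u)+c_3u^3,\qquad\cQ(u,v)=\tfrac{c_1}2u_xv_x+\tfrac{c_2}2(uv_{xx}+vu_{xx}).
\]
Let $u$ be a solution in the class \eqref{class}, with $s=-\frac14$ and $T\le1$. Set
\[
g=P_1u_0,\qquad w_1=\int_0^tP_1(\px^4u+F)\,dt',\qquad w_N=\px^{-1}u_N\quad(N\ge2).
\]
Then $u_1=g+\px w_1$, $\cL w_1=P_1F+\px^4g$, and $\cL w_N=P_NF$ for $N\ge2$.

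Let $\cB$ be the bilinear multiplier with symbol
\[
-\frac{c_1\xi_1\xi_2+c_2(\xi_1^2+\xi_2^2)}{10(\xi_1^2+\xi_1\xi_2+\xi_2^2)}.
\]
Since $(\xi_1+\xi_2)^5-\xi_1^5-\xi_2^5=5\xi_1\xi_2(\xi_1+\xi_2)(\xi_1^2+\xi_1\xi_2+\xi_2^2)$, we have
\begin{equation}\label{nf}
\cL\cB(v,v')=\px\cQ(\px v,\px v')+\cB(\cL v,v')+\cB(v,\cL v').
\end{equation}
The symbol is homogeneous of degree $0$ and smooth away from the origin. Thus $\cB$ is a product on each pair of dyadic blocks $(K,K')\ne(1,1)$. Write $\sum'$ for the sum over these pairs, and put
\[
\cB_u=\sum\nolimits'\cB(w_K,w_{K'}),\qquad z=u-\cB_u.
\]
We measure $u$ by
\begin{equation}\label{defe}
e_1=\|u_1\|_{S_1}+\|w_1\|_{L^{8/3}_xL^\infty_T},\qquad e_N=N^{-\frac14}\|u_N\|_{S_N}\quad(N\ge2).
\end{equation}
Let $E=\|e\|_{\ell^2}$ and $e_N^*=\sum_{K\gtrsim N}(N/K)^{1/2}e_K$. Note that $\|g\|_{L^2}\le e_1$.

\begin{proposition}\label{multi}
We have
\begin{equation}\label{w1}
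\|w_1\|_{L^{8/3}_xL^\infty_T}\lesssim\|u_1\|_{S_1}+\|u\|_{X^{-1/4}(T)}^2+\|u\|_{X^{-1/4}(T)}^3.
\end{equation}
If $E\le1$, then $\cL z_N=c_2g\px^3z_N+G_N$, where
\begin{equation}\label{multi1}
N\|P_N\cB_u\|_{S_N}+\|G_N\|_{S_N'}\lesssim N^{\frac14}Ee_N^*.
\end{equation}
\end{proposition}

We prepare the proof with two lemmas. By the inequalities of H\"older and Bernstein, for $2\le p\le\infty$,
\begin{equation}\label{table}
\begin{aligned}
\|u_K\|_{L^p_xL^2_T}&\lesssim K^{\frac4p-\frac74}e_K,&\|u_K\|_{L^2_xL^\infty_T}&\lesssim K^{\frac32}e_K,\\
\|u_K\|_{L^4_xL^\infty_T}&\lesssim K^{\frac12}e_K,&\|u_K\|_{L^\infty_{x,T}}&\lesssim K^{\frac34}e_K.
\end{aligned}
\end{equation}
For $K\ge2$, the function $Kw_K$ satisfies the same bounds. Also $\|w_1\|_{L^p_xL^\infty_T}\lesssim e_1$ for $p\ge\frac83$.

\begin{lemma}\label{bdry}
We have $N\|P_N\cB_u\|_{S_N}\lesssim N^{1/4}Ee_N^*$.
\end{lemma}

\begin{proof}
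Let $K'\le K$, with $K\ge2$ and $K\gtrsim N$. For the $L^2_xL^\infty_T$ norm, put both factors in $L^4_xL^\infty_T$. For the other three norms, put $w_{K'}$ in $L^\infty_{x,T}$. This gives
\[
N^{\frac34}\|P_N\cB(w_K,w_{K'})\|_{S_N}\lesssim(N/K)^{\frac12}(K')^{-\frac14}e_Ke_{K'},
\]
which sums to the claim.
\end{proof}

\begin{lemma}\label{cubic}
If $E\le1$, then
\[
\|P_N\px(u^3)\|_{S_N'}+\Big\|P_N\sum\nolimits'\cB(w_{K_1},P_{K'}F)\Big\|_{S_N'}\lesssim N^{\frac14}E^2e_N^*.
\]
\end{lemma}

\begin{proof}
If $K_1\not\sim N$, only $O(1)$ values of $K'$ contribute. If $K_1\sim N$, we group the values $K'\lesssim N$ into one block, on which $\cB$ is again a product. Now decompose each $u$ dyadically. Call $K$ the largest frequency of a factor, so that $K\gtrsim N$. In a quartic term, put the factor $u$ of lowest frequency in $L^\infty_{x,T}$. After summation this costs $K^{3/4}E$, which is less than the two derivatives in $\cQ$. It is then enough to treat the products
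\begin{align*}
&\text{(I)}\quad K\,u_{K_1}u_{K_2}u_K,&&K_1\le K_2\le K,\\
&\text{(II)}\quad K^2w_{K_1}u_{K_2}u_K,&&K_2\le K,\quad K_1\ll K\text{ or }K_1=1.
\end{align*}
Indeed, the terms containing $w_{K_1}$ with $2\le K_1\sim K$ are of type (I).

If $K\sim N$, we estimate in $L^1_xL^2_T$, with $u_K\in L^\infty_xL^2_T$ and the other factors in $L^2_xL^\infty_T$. If $K\gg N$, then $K_2\sim K$. We then estimate in $L^2_xL^1_T$, with $u_{K_2},u_K\in L^\infty_xL^2_T$ and the first factor in $L^2_xL^\infty_T$. In both cases, when the first factor is $w_1$, we use instead $w_1\in L^{8/3}_xL^\infty_T$ and $u_K\in L^8_xL^2_T$. By \eqref{table}, the $S_N'$ norm is at most a constant times $N^{1/4}e_{K_1}e_{K_2}e_K$ times
\[
\begin{array}{c|cc}
&K\sim N&K\gg N\\\hline
\text{(I)}&(K_1/K)^{3/2}(K_2/K)^{3/2}&(K_1/K)^{3/2}N/K\\
\text{(II)},\ K_1\ge2&(K_1/K)^{1/2}(K_2/K)^{3/2}&(K_1/K)^{1/2}N/K\\
\text{(II)},\ K_1=1&(K_2/K)^{3/2}&N/K
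\end{array}
\]
Summing in $K_1$, $K_2$ and $K$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{multi}]
For \eqref{w1}, we bound $P_1(\px^4u+F)$ in $L^{8/3}_xL^1_T$. In $P_1F$ the two highest frequencies $K,K'$ are comparable. By \eqref{table},
\begin{align*}
\|\cQ(u_K,u_{K'})\|_{L^{8/3}_xL^1_T}&\lesssim K^2\|u_K\|_{L^{16/3}_xL^2_T}\|u_{K'}\|_{L^{16/3}_xL^2_T}\lesssim e_Ke_{K'},\\
\|u_{K_1}u_Ku_{K'}\|_{L^2_xL^1_T}&\lesssim K_1^{\frac32}K^{-\frac72}e_{K_1}e_Ke_{K'}.
\end{align*}
Here $e_1$ can be replaced by $\|u_1\|_{S_1}$. The inequalities of Bernstein and Cauchy--Schwarz give \eqref{w1}.

In the same way $P_NF\in L^\infty_xL^1_T$ for each $N$. The functions $w_N$ are thus absolutely continuous in $t$, and \eqref{nf} applies to them. It gives
\begin{align*}
\cL z={}&2\px\cQ(g,u-u_1)+\px\cQ(u_1,u_1)-2\sum_{K\ge2}\cB(w_K,\px^4g)\\
&+c_3\px(u^3)-2\sum\nolimits'\cB(w_K,P_{K'}F).
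\end{align*}
The second line is covered by Lemma \ref{cubic}. After applying $P_N$, the second and third terms are $O(N^{1/4}Ee_N^*)$ in $L^\infty_TL^2_x$, by Bernstein's inequality.

The first term is $c_2g\px^3(u-u_1)$ plus terms with at most two derivatives on $u$. We have
\[
\|(\px^jg)v\|_{L^2_{x,T}}+N\|[P_N,g]v\|_{L^2_{x,T}}\lesssim_j\|g\|_{L^2}\|v\|_{L^\infty_xL^2_T}.
\]
Hence $2P_N\px\cQ(g,u-u_1)-c_2g\px^3u_N$ is $O(N^{1/4}Ee_N^*)$ in $L^2_{x,T}$. Finally,
\[
\|g\px^3(u_N-z_N)\|_{L^2_{x,T}}\lesssim\|g\|_{L^2}N\|P_N\cB_u\|_{S_N},
\]
and Lemma \ref{bdry} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

We rely on the following result of Ponce \cite{Po}, in the form given in \cite[Theorem 6.1]{KP}.

\begin{theorem}\label{smooth}
Each $u_0\in H^\infty(\R)$ gives rise to a unique solution of \eqref{5KdV} in $C([0,T];H^\infty(\R))$, where $T>0$ is a nonincreasing function of $\|u_0\|_{H^4}$.
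\end{theorem}

For dyadic $\lambda\le1$, the scaling \eqref{scaling} preserves the class \eqref{class}, and $\|u_\lambda(0)\|_{H^{-1/4}}\le\lambda^{5/4}\|u_0\|_{H^{-1/4}}$. It is therefore enough to consider data which are small in $H^{-1/4}$, on the interval $[0,1]$.

\subsection{\textit{A priori} estimates}
Call a sequence $(\omega_N)$ a \emph{weight} if $\omega_1=1$ and $\omega_N\le\omega_{2N}\le2^{|s|+6}\omega_N$.

\begin{proposition}\label{apriori}
Let $T\le1$, and let $u\in C([0,T];H^{-1/4})\cap X^{-1/4}(T)$ be a solution with $\|u_0\|_{H^{-1/4}}$ small enough. Then, for every weight,
\begin{equation}\label{apriori1}
\sum_N\omega_N^2e_N^2\lesssim\sum_N\omega_N^2N^{-\frac12}\|P_Nu_0\|_{L^2}^2.
\end{equation}
\end{proposition}

\begin{proof}
As long as $E\le1$, Propositions \ref{linear} and \ref{multi} give
\[
e_N\lesssim N^{-\frac14}\|P_Nu_0\|_{L^2}+Ee_N^*+E^2\mathbf 1_{N=1}.
\]
By Schur's test, $\|\omega e^*\|_{\ell^2}\lesssim\|\omega e\|_{\ell^2}$. Each $u_N$ is bounded and continuous on $\R\times[0,T]$. By dominated convergence, $E$ is thus a continuous function of $T$, and its limit at $T=0$ is $O(\|u_0\|_{H^{-1/4}})$. A continuity argument yields $E\lesssim\|u_0\|_{H^{-1/4}}$. For bounded weights, we can now absorb the nonlinear terms and obtain \eqref{apriori1}. The general case follows by truncating $\omega$.
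\end{proof}

\subsection{The difference of two solutions and uniqueness}
Let $u,\tilde u$ be two such solutions. Define $d_N$ as in \eqref{defe}, with $u-\tilde u$ and $w_1-\tilde w_1$. We have
\[
(\cL-c_2g\px^3)(z_N-\tilde z_N)=G_N-\tilde G_N+c_2(g-\tilde g)\px^3\tilde z_N.
\]
The last term is $O(N\|g-\tilde g\|_{L^2}\|\tilde z_N\|_{S_N})$ in $L^2_{x,T}$. The estimates of Section 3 are multilinear, so they apply to all other differences. Given $N_0\ge1$, we use Proposition \ref{linear} for $N\le N_0$ and the triangle inequality for $N>N_0$. After absorbing the small terms, we find
\begin{equation}\label{diff}
\|d\|_{\ell^2}\lesssim N_0\|u_0-\tilde u_0\|_{H^{-1/4}}+\|e+\tilde e\|_{\ell^2(N>N_0)}.
\end{equation}
If $u_0=\tilde u_0$, letting $N_0\to\infty$ gives $u=\tilde u$. For large solutions, we rescale and repeat this finitely many times.

\subsection{Existence and continuity of the flow}
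Let $u_{0,n}\to u_0$ in $H^s$, all these data being small in $H^{-1/4}$. Suppose that the solutions $u^n$ with data $u_{0,n}$ exist on $[0,1]$. As in \cite{KT}, compactness provides a weight with $\omega_NN^{-s-1/4}\to\infty$ for which the right side of \eqref{apriori1} is bounded in $n$. The high-frequency tails of $u^n$ are then uniformly small in $X^s(1)$. By \eqref{diff}, the sequence $(u^n)$ is Cauchy in $X^s(1)$, hence in $C([0,1];H^s)$. Its limit solves \eqref{5KdV}.

Take first $u_{0,n}=P_{\le2^n}u_0$. The smooth solutions exist on $[0,1]$, by Theorem \ref{smooth} and \eqref{apriori1} with $\omega_N=N^{17/4}$. This proves existence. The same argument for a general sequence proves continuity.\qed

\section{Approximate solutions}

We now turn to Theorem \ref{ill}. After rescaling, the equation is
\[
\cR(u):=\cL u+\px(u^3)=0.
\]
It conserves $\int u^2$ and $\mathcal E(u)=\int(u_{xx}^2-\frac12u^4)$, and its smooth solutions are global by Corollary \ref{global}. A real function $v\in C^1(I;H^\infty)$ is called an \emph{$\eta$-solution} on $I\subset[0,1]$ if $\|\cR(v)\|_{L^1_IL^2_x}\le\eta$. Its $L^2$ norm then varies by at most $\eta$.

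Fix $0<\delta<\frac1{10}$ with $s+\frac14+2\delta\le0$. To a large number $b$ we attach
\[
B=b^p,\qquad N=B^{100/\delta},\qquad h=N^{-q},\qquad\varepsilon=h^{60}B^{-\frac14},\qquad\tilde b=h^{-5}.
\]
A tilde marks the same quantities attached to $\tilde b$. We also set
\begin{gather*}
\tau_*=20\log(1/\tilde h),\qquad t_*=N^{-\delta}\tau_*,\qquad x_*=10h^{-4}t_*,\\
t_1=t_*-h^{\frac12},\quad t_2=t_*+h^{\frac12},\quad t_3=3t_*-h^4B^2,\quad t_4=3t_*+h^4B^2.
\end{gather*}
Thus $\tau_*\sim\log N$ and $\tilde t_4<t_1<t_4\le B^{-99}$.

Exponents denoted by $C$ are absolute. We choose $p$ and $q$ so that $b^C\le B^{1/100}$ and $N^C\le h^{-1/100}$ for the finitely many such exponents below. We then fix $M$ with $h^M\le\tilde h^{200}$. Implicit constants may depend on $\delta,p,q,M$, and $b$ is taken large last.

A function is \emph{negligible} if each of its Schwartz seminorms in $x$ is $O(h^m)$ for every $m$. Unless stated otherwise, remainders which are functions of $x$ are measured in $L^2$. We write $a\in\cS_\Lambda(\rho)$ if
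\[
\|\langle x/\Lambda\rangle^m\px^na\|_{L^2}\lesssim_{m,n}\rho\Lambda^n\qquad\text{for all }m,n.
\]
Let $\Pi_b=\chi(x/b)\chi(D/b)$. A pair of real data is \emph{admissible at scale $b$} if
\begin{equation}\label{adm}
f^-=\Pi_bf,\qquad f^+=f^-+h^{60}\px\Pi_b\psi,\qquad\|f\|_{L^2},\|\psi\|_{L^2}\le b.
\end{equation}
Then $\Pi_bf,\Pi_b\psi\in\cS_b(b)$ with universal constants. Theorem \ref{ill} will follow by iterating the next result, which is proved in Section 7.

\begin{proposition}\label{step}
Let $b$ be large and let $f^\pm$ be admissible at scale $b$. There is a pair $\tilde f^\pm$, admissible at scale $\tilde b$, with $\|\tilde f^--f^-\|_{H^s}\le b^{-1}$ and the following property, for each sign. Let $u^\pm,\tilde u^\pm$ be the solutions with data $f^\pm,\tilde f^\pm$. Suppose that $0\le t_0\le\tilde t_4$, and that $v$ is an $\tilde\varepsilon$-solution on $[t_0,1]$ with $\|(v-\tilde u^\pm)(t_0)\|_{L^2}\le\tilde\varepsilon$. Then there is an $\varepsilon$-solution $v^\flat$ on $[t_4,1]$ such that
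\[
\|(v^\flat-u^\pm)(t_4)\|_{L^2}\le\varepsilon,\qquad\|v-v^\flat\|_{L^2([-1,1]\times[t_4,1])}\le\varepsilon.
\]
\end{proposition}

\subsection{The unstable wave train}
Put $X=x-x_*$, $\mu=N^{(\delta-5)/2}$ and
\[
\theta=NX+N^5t,\qquad\tau=N^\delta t,\qquad z=\mu N(X+5N^4t),\qquad y=N^{-\delta}z.
\]

\begin{lemma}\label{train}
There are real functions on $[0,t_2]$, given by finite sums
\[
U^\pm=\mu N^2\sum_{n\text{ odd}}A_n^\pm(\tau,y,z)e^{in\theta}
\]
and supported in $|X|<N^4$, with the following properties.
\begin{itemize}
\item[(a)] The functions $A_1^\pm-\chi(y)e^{-3i\chi(y)^2\tau}$ and $A_n^\pm$, $|n|\ge3$, are uniformly $O(N^{-\delta/5})$, with all derivatives. In particular $\|U^-(0)\|_{H^s}\lesssim N^{-\delta}$.
\item[(b)] Each derivative of order $j$ of $\cR(U^\pm)$ in $(x,t)$ is $O(h^MN^{5j})$.
\item[(c)] Up to a negligible function, $(U^+-U^-)(0)=\tilde h^{60}\px\tilde\psi$, where $\tilde\psi\in\cS_{N^5}(1)$ as a function of $X$.
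\item[(d)] $\Delta:=\int\big((U^+)^4-(U^-)^4\big)(x,t_*)\,dx\sim N^{2\delta-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
With $\mathsf D=-i(\partial_z+N^{-\delta}\partial_y)$, we have $\cR(U)=\mu^3N^7\sum\rho_ne^{in\theta}$, where
\[
\rho_n=\partial_\tau A_n+\frac i{\mu^2}\big(n+5\mu\mathsf D-(n+\mu\mathsf D)^5\big)A_n+i(n+\mu\mathsf D)\sum_{n_1+n_2+n_3=n}A_{n_1}A_{n_2}A_{n_3}.
\]
To leading order, $\rho_1=0$ is the focusing Schr\"odinger equation
\begin{equation}\label{nls}
\partial_\tau A+10i\partial_z^2A+3i|A|^2A=0.
\end{equation}
Let $\kappa_0^2=\frac3{10}$. Let $\cA$ be the algebra of trigonometric polynomials in $\kappa_0z$, of bounded degree, whose coefficients are supported in $|y|\le2$ and have each derivative bounded by a power of $\log N$ on $0\le\tau\le\tau_*+1$. We always keep $A_{-n}=\overline{A_n}$, and we alternate two corrections.
\begin{itemize}
\item[(i)] For $|n|\ge3$, subtract $\mu^2\rho_n/(i(n-n^5))$ from $A_n$. This removes $\rho_n$, and creates errors which are smaller by a factor $\mu$.
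\item[(ii)] Add to $A_1$ the solution of a linearization of \eqref{nls}, with source $-\rho_1$ and zero initial value.
\end{itemize}

For $U^-$, start from $A^0=\chi(y)e^{-3i\chi^2\tau}$ and linearize there. Nothing depends on $z$. For a correction $e^{-3i\chi^2\tau}\beta$, the linearized equation is $\partial_\tau\beta=-3i\chi^2(\beta+\bar\beta)$. Its generator is nilpotent, so (ii) preserves $\cA$. After the first use of (i), all $\rho_n$ lie in $N^{-\delta}\cA$. Each further round (ii), (i) gains a factor $N^{-\delta}$. Finitely many rounds give (b).

For $U^+$, let $\sigma=N^{-\delta/4}$ and $\varsigma(\tau)=\sigma e^{3(\tau-\tau_*)}$. On $|y|\le1$, the linearization at $A^0$ is
\[
\partial_\tau\beta=-10i\partial_z^2\beta-3i(\beta+\bar\beta).
\]
It has the solution $\beta_0=(1-i)\varsigma\chi(2y)\cos\kappa_0z$. Its propagator has norm at most $e^{3\tau}$ on periodic $L^2_z$, so (ii) preserves $\varsigma\cA$. Add $e^{-3i\tau}\beta_0$ to $A_1^-$, and apply the corrections to the differences $\rho_n^+-\rho_n^-$. These are supported in $|y|\le1$. After (i) they lie in $\sigma\varsigma\cA$, and each further round gains $\sigma$. This proves (b), with
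\[
A_n^+-A_n^-\in\varsigma\cA,\qquad A_1^+-A_1^--e^{-3i\tau}\beta_0\in\sigma\varsigma\cA,\qquad A_n^\pm\in\mu^2\cA\quad(|n|\ge3).
\]
We have $\|U^\pm\|_{L^2}\lesssim N^{1/4+3\delta/4}$, and the frequencies $|\xi|\le N/2$ contribute $O(h^m)$ for all $m$. Thus (a) holds. Since $\varsigma(0)=\sigma\tilde h^{60}$, repeated integration by parts against $e^{in\theta}$ gives (c).

Finally, $A_1^\pm$ solve \eqref{nls} modulo $N^{-\delta}\cA$. The mean in $z$ of $10|\partial_zA_1^\pm|^2-\frac32|A_1^\pm|^4$ is therefore conserved to that accuracy. The initial values for the two signs differ by $O(\tilde h^{60})$. At $\tau=\tau_*$, the mean of $|A_1^+|^4-|A_1^-|^4$ is thus $2\sigma^2\chi(2y)^2+o(\sigma^2)$. Terms oscillating in $\theta$ or $z$ have integral $O(h^m)$ for all $m$. Hence $\Delta\sim\sigma^2(\mu N^2)^4N^\delta/(\mu N)$, which is (d).
\end{proof}

\subsection{Small wave packets}
Let
\[
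k_1=1,\qquad k_2,k_3=\tfrac14\Big(-1\pm\sqrt{2\sqrt{13}-1}\Big)=0.37305\ldots,\ -0.87305\ldots
\]
and $\gamma_j=(k_j,k_j^5)$. Since $k_2+k_3=k_2^5+k_3^5=-\frac12$ and $k_2-k_3$ is irrational, we have, for $n\in\mathbb Z^3$,
\begin{equation}\label{res}
n_1\gamma_1+n_2\gamma_2+n_3\gamma_3=0\iff n\in\mathbb Z(1,2,2).
\end{equation}
We use the fast time $r=(t-3t_*)/h^4$. For $\gamma=(\kappa,\omega)$ in the group generated by the $\gamma_j$, set $e_\gamma=e^{i(\kappa x+\omega r)/h}$. For a sum $\sum A_\gamma e_\gamma$, the equation becomes
\begin{equation}\label{system}
\Big(\partial_r+\frac ih\big(\omega-(\kappa+hD)^5\big)\Big)A_\gamma=-ih^3(\kappa+hD)\sum_{\gamma'+\gamma''+\gamma'''=\gamma}A_{\gamma'}A_{\gamma''}A_{\gamma'''}.
\end{equation}
Call $\gamma$ \emph{characteristic} if $\omega=\kappa^5$. The propagator of the left side is then $E_\kappa(r)=\exp\big(\frac{ir}h((\kappa+hD)^5-\kappa^5)\big)$, and
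\begin{equation}\label{comm}
(x+5\kappa^4r)E_\kappa(r)=E_\kappa(r)\big(x-5r((\kappa+hD)^4-\kappa^4)\big).
\end{equation}

Let $\cK_\gamma$ be $-ih^3(\kappa+hD)$ followed by an inverse of the left side of \eqref{system}, chosen as follows. If $\gamma\ne0$ is characteristic, take the Duhamel integral from $r=-B^2$. If $\gamma=0$, take the Duhamel integral from $r=+B^2$. Otherwise, take the Neumann series around $\frac ih(\omega-\kappa^5)$, truncated at a high order. In the last case $\cK_\gamma$ is a differential operator, with leading term
\begin{equation}\label{lead}
-h^4\kappa/(\omega-\kappa^5).
\end{equation}
On functions for which $\px$ and $\partial_r$ cost a factor $B$, each order of the series gains $hB$.

Given solutions of the homogeneous equations, called \emph{leaves}, Picard iteration produces \emph{terms}. A leaf is a term. If three terms have indices with sum $\gamma$, then $\cK_\gamma$ applied to their product is a term of index $\gamma$. Each use of some $\cK_\gamma$ is a \emph{vertex}. The leaves of the $j$-th packet with profile $a$ are $E_{k_j}(r)a$, of index $\gamma_j$, and its conjugate, of index $-\gamma_j$. We write $Q_j[a]=e_{\gamma_j}E_{k_j}(r)a$ for the corresponding free wave.

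\begin{lemma}\label{packet}
Let $a\in\cS_B(\rho)$ with $\rho\le h^2$. Let $Z_j[a]=\sum A_\gamma e_\gamma$ collect the terms built from the $j$-th packet, up to a fixed large number of vertices. Then $Z_j[a]$ is an $h^M$-solution on $[0,t_4]$. Moreover $Z_j[a]=2\Re Q_j[a]+O(h^{-1}B^C\rho^3)$, and
\[
\Big\|\Big\langle\frac{x+5k_j^4r}{B+hB|r|}\Big\rangle^m\px^nZ_j[a]\Big\|_{L^2}\lesssim_{m,n}\rho h^{-n}.
\]
\end{lemma}

\begin{proof}
Measure the amplitudes with the displayed weights, each derivative in $(x,r)$ costing $B$. By \eqref{comm}, the leaves have size $\rho$. All indices are odd multiples of $\gamma_j$, and only $\pm\gamma_j$ are characteristic. Since $|r|\le h^{-4}$, \eqref{comm} shows that $\cK_\gamma$ costs at most $h^{-1}$. Each vertex therefore gains $h^{-1}B^C\rho^2\le h$.
\end{proof}

\subsection{Transmission of the probe}
The center of $Q_1[a]$ passes through $x_*$ at time $t_*$, and through $0$ at time $3t_*$.

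\begin{lemma}\label{probe}
Let $a\in\cS_B(\rho)$ with $\rho=h^{33}N^C$. There are profiles $a^\pm\in\cS_B(\rho)$ with
\begin{equation}\label{phase}
a^+-a^--\tfrac{6i}{25}h^7\Delta\,a\in\cS_B(h^{7+\frac1{10}}\rho),
\end{equation}
and real functions $J^\pm$ on $[t_1,t_2]$ with the following properties. They are bounded in $H^2$ and negligible outside $|X|\le6h^{-7/2}$. The sum $U^\pm+J^\pm$ is an $h^{64}$-solution. Up to $O(h^{64})$, we have $J^\pm=Z_1[a]$ at time $t_1$, and $J^\pm=Z_1[a^\pm]$ at time $t_2$.
\end{lemma}

\begin{proof}
We drop the sign and put $V=3U^2$. The function $e^{\zeta X+\zeta^5t}m$ solves the linearized equation $\cL v+\px(Vv)=0$ if
\begin{equation}\label{transport}
5\zeta^4\px m=\partial_tm+\zeta Vm+\px(Vm)-\sum_{l=2}^5\binom5l\zeta^{5-l}\px^lm.
\end{equation}
Solve this by a formal series $m=1+\sum_{j\ge3}\zeta^{-j}m_j(X,t)$, with $m_j=0$ for $X\ge N^4$. By induction, a derivative of order $l$ of $m_j$ is pointwise $O(N^{C(j+l)}\langle X\rangle^{j/4})$. Moreover $m_j$ is a polynomial in $X$ on $X\le-N^4$.

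We compute these polynomials, omitting errors $O(h^MN^{Cj})$ due to $\cR(U)$. By \eqref{transport}, $m_3,\dots,m_6$ do not depend on $X$ there. The series $\Theta=\log m$ satisfies $\Theta=-\frac1{5\zeta^3}\int_X^\infty V+O(\zeta^{-4})$ and
\[
\Theta_t=5\zeta^4\Theta_x+10\zeta^3\Theta_x^2-\zeta V-V\Theta_x-V_x+\sum_{l=2}^5\binom5l\zeta^{5-l}\px^l\Theta+O(\zeta^{-4}).
\]
Integrate over $|X|\le N^4$. The sum over $l$ contributes $O(\zeta^{-4})$, since $\Theta_x=O(\zeta^{-7})$ on $X\le-N^4$. As $\int V_t=0$, we obtain
\[
\Theta(-N^4,t)=-\frac1{5\zeta^3}\int V+\frac1{25\zeta^7}\int(V^2+XV_t)+O(\zeta^{-8}).
\]
The equation gives $\frac d{dt}\int XU^2=\int(-5U_{xx}^2+\frac32U^4)$. On $X\le-N^4$, it follows that $m_3,\dots,m_6$ are constants determined by $\int U^2$, and that
\[
m_7=\frac1{25}\Big(6\int U^4-15\,\mathcal E(U)\Big).
\]
By \eqref{transport}, $m_j$ has degree at most $(j-7)/4$ there, for $j\ge7$.

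Now put $J=2\Re\sum_{j\le j_0}m_j\px^{-j}Q_1[a]$, with $j_0$ large. To define $\px^{-j}$, we first remove the negligible part of $a$ at frequencies $|\xi|\gtrsim1/h$. By \eqref{comm}, $Q_1[a]$ is negligible outside
\[
|X+5h^{-4}(t-t_*)|\le h^{-13/4}.
\]
Thus the $j$-th term is $O(h^{j/8}N^{Cj}\rho)$, and $J$ solves the linearized equation up to $O(h^M)$. The remainder $\px(3UJ^2+J^3)$ is $O(h^{65}N^C)$ in $L^1_tL^2_x$. At time $t_1$ the wave lies where $m=1$. At time $t_2$ it lies where the $m_j$ are polynomials, and $X=(x+5r)-5h^{-7/2}$. By \eqref{comm}, multiplication by $X$ then acts on profiles as a map $\cS_B(\rho)\to\cS_B(h^{-7/2}\rho)$. This defines $a^\pm$, and Lemma \ref{packet} lets us pass from $2\Re Q_1$ to $Z_1$.

The terms with $j\ge8$ contribute at most $h^{7+(j-7)/8}N^{Cj}\rho$ to $a^\pm$. By Lemma \ref{train} (b) and (c), the conserved quantities of $U^+$ and $U^-$ differ by $O(h^{100})$. Finally $\px^{-7}$ acts on profiles as $ih^7(1+hD)^{-7}$, and $\int U^4$ varies by $O(h^{1/2}N^C)$ on $[t_*,t_2]$. This proves \eqref{phase}.
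\end{proof}

\subsection{The resonant interaction}
Put $a_2=h^3\chi(Bx)$ and $a_3=h^3\chi(x/B)$.

\begin{lemma}\label{collision}
Let $W^-,\Psi\in\cS_b(b)$ be real and supported in $|x|\le2b$, and let $W^+=W^-+h^{60}\px\Psi$. There are a profile $a\in\cS_B(h^{33}N^C)$, a real function $W^0\in\cS_B(B)$ with $W^0=W^-+O(h)$, and $h^M$-solutions $Y^\pm$ on $[t_3,t_4]$ with $\|Y^\pm\|_{H^2}\le B^3$, such that:
\begin{itemize}
\item[(a)] with $a^\pm$ given by Lemma \ref{probe}, at time $t_3$ we have
\[
Y^\pm=W^0+Z_1[a^\pm]+Z_2[a_2]+Z_3[a_3]+O(h^{60}B^{-\frac12});
\]
\item[(b)] $Y^\pm(t_4)-W^\pm$ is $O(h)$, and is negligible on $x\ge-B$.
\end{itemize}
\end{lemma}

\begin{proof}
We work on $|r|\le B^2$, and choose $a$ at the end. Take as leaves those of the three packets with profiles $a^\pm,a_2,a_3$, together with $E_0(r-B^2)W^\pm$, of index $0$. Let $Y^\pm=\sum A_\gamma^\pm e_\gamma$ collect the terms up to the number of vertices used in Lemma \ref{packet}. A term is \emph{pure} if all its leaves belong to a single packet.

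\smallskip
\noindent\textit{Size and location of the terms.} Say that $A$ has size $\rho$ and lives on a set $\mathcal Z\subset\R^2$ if, for all $m$ and all multi-indices $\mathbf n$,
\[
\|\langle B^{-1}\operatorname{dist}((x,r),\mathcal Z)\rangle^m\partial_{x,r}^{\mathbf n}A\|_{L^2_x}\lesssim\rho B^{|\mathbf n|}.
\]
For characteristic $\gamma$, let $\ell_\gamma$ be the line $x+5\kappa^4r=0$. We claim the following for each term of index $\gamma$.
\begin{itemize}
\item Its size is the product of the sizes of its leaves and of a factor $h^3B^C$ for each vertex. This factor is $h^4B^C$ for a vertex whose index is zero or noncharacteristic.
\item It lives on the union of the origin and finitely many half-lines from the origin. Each of them lies on some $\ell_{\gamma'}$, where $\gamma$ is an odd multiple of $\gamma'$.
\item Half-lines in $r<0$ occur only if $\gamma=0$ or the term is pure.
\end{itemize}
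This follows by induction. A product lives on the intersection of the three sets, because distinct half-lines separate at a linear rate. We have $\ell_{\gamma'}=\ell_{\gamma''}$ only if $\gamma'=\pm\gamma''$, and a sum of three odd multiples is an odd multiple. If $\gamma$ is noncharacteristic, $\cK_\gamma$ is local. If $\gamma$ is characteristic and is an odd multiple of a characteristic $\gamma'$, then $\gamma=\pm\gamma'$. In that case \eqref{comm} shows that $\cK_\gamma$ propagates along $\ell_\gamma$, and forward if $\gamma\ne0$.

Consequently $Y^\pm$ is an $h^M$-solution. At $r=B^2$ we have $A_0^\pm=W^\pm$, and all other amplitudes are negligible on $x\ge-B$. This is (b). At $r=-B^2$, only $A_0^\pm$ and the pure terms are not negligible. Put $W^0=A_0^-(\cdot,-B^2)$. It remains to make $A_0^+-A_0^-$ small at $r=-B^2$.

\smallskip
\noindent\textit{The zero mode.} The leaves of index $0$ contribute $h^{60}\px\Psi+O(h^{63})$ to this difference. Other terms containing $W^+-W^-$ are $O(h^{63})$, and so are terms with two or more leaves from the first packet. The remaining terms have exactly one such leaf, with profile $a^+-a^-$ of size $h^{40}N^C$. By \eqref{res}, they have at least two leaves from each of the other packets. If they have three vertices or more, their size is at most $h^{40+12+10}N^C$.

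We are left with two vertices and leaves of indices $\pm(\gamma_1,\gamma_2,\gamma_2,\gamma_3,\gamma_3)$. Let $k,k'$ be the frequencies of the two leaves at the outer vertex. The inner index is $-(k+k',k^5+k'^5)$. It is noncharacteristic, and \eqref{lead} equals $\frac15h^4\mathfrak q(k,k')$, where
\[
\mathfrak q(k,k')=\frac1{kk'(k^2+kk'+k'^2)}.
\]
The sum of $\mathfrak q$ over the ten pairs of leaves is
\begin{align*}
\Sigma&=2\mathfrak q(1,k_2)+2\mathfrak q(1,k_3)+\mathfrak q(k_2,k_2)+\mathfrak q(k_3,k_3)+4\mathfrak q(k_2,k_3)\\
&\approx3.55-2.58+17.21+0.57-21.33,
\end{align*}
each entry being correct to within $0.01$. Thus $\Sigma\ne0$. Each pair occurs in $36$ orderings, and we divide by $2!\,2!$ for the repeated leaves. Replacing $E_\kappa(r)$ by the translation by $5\kappa^4r$ gives a relative error $hB^C$. Therefore, up to $O(h^{61}N^C)$, the difference $(A_0^+-A_0^-)(\cdot,-B^2)$ is the $x$-derivative of
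\begin{equation}\label{match}
h^{60}\Psi+\frac{18}5\Sigma h^8\Re\int(a^+-a^-)(x+5r)\,a_2^2(x+5k_2^4r)\,a_3^2(x+5k_3^4r)\,dr.
\end{equation}
Let $\nu=1-k_2^{-4}$, and choose
\[
a(x)=\frac{625\,i\,k_2^4}{108\,\Sigma\|\chi\|_{L^2}^2}\,\frac{h^{33}B}{\Delta}\,\Psi(x/\nu).
\]
Insert \eqref{phase} into \eqref{match}. Its remainder contributes $O(h^{60+1/10}N^C)$ in $H^1$. On the support of the main term, we have $x+5r=\nu x+O(B^{-1})$ and $|x|+|r|\lesssim b$, so that $a_3=h^3$. Also $\int a_2^2\,dr=h^6\|\chi\|_{L^2}^2/(5k_2^4B)$. The two parts of \eqref{match} thus cancel up to $O(h^{60}b^CB^{-1})$ in $H^1$. This proves (a).
\end{proof}

\section{Energy estimates}

We need two results on $\eta$-solutions. The first shows that errors grow no faster than the unstable mode of Lemma \ref{train}. The second allows us to discard waves that have played their role, without knowing their later behavior.

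\begin{proposition}\label{stab}
Let $v,R$ be $\eta$-solutions on $I=[t_0,t']$, with $\|(v-R)(t_0)\|_{L^2}\le\eta$ and $\|R\|_{L^\infty_IH^2}\le N^5$.
\begin{itemize}
\item[(a)] If $\|RR_x\|_{L^1_IL^\infty_x}\lesssim1$ and $\eta\le h$, then $\|v-R\|_{L^\infty_IL^2_x}\lesssim\eta$.
\item[(b)] Let $I\subset[0,t_*]$ and $R=U^\pm+R'$, where $\|R'\|_{L^\infty_IH^2}\lesssim B^3$ and $U^\pm R'$ is negligible. If $\eta\le h\tilde h^{60}$, then $\|v-R\|_{L^\infty_IL^2_x}\lesssim\tilde h^{-60}\eta$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{split}
There is an absolute constant $C_1$ with the following property. Let $b\le\Lambda\le N^5$ and $h^{100}\le\eta\le1$. Let $v$ be an $\eta$-solution on $I=[t_0,1]$ with $\|v(t_0)-g_1-g_2\|_{L^2}\le\eta$. Assume that $g_1\in\cS_\Lambda(\Lambda)$, that $\|g_2\|_{L^2}\le\Lambda$, and that $g_2$ is supported in $x\le-\Lambda^{C_1}$. Then $v=v_1+v_2$, where $v_1,v_2$ are $\Lambda^{C_1}\eta$-solutions, $v_1$ is supported in $x\ge-\Lambda^{C_1}$, and
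\[
\|v_1(t_0)-g_1\|_{L^2}+\|v_2\|_{L^2([-1,1]\times I)}\le\Lambda^{C_1}\eta.
\]
\end{proposition}

Both proofs use some rough bounds.

\begin{lemma}\label{rough}
Let $v$ be a $1$-solution on $I$ with $\|v\|_{L^\infty_IL^2_x}\lesssim\Lambda$, where $\Lambda\ge1$. For all dyadic $K$,
\[
K^2\|P_Kv\|_{L^\infty_xL^2_I}+K^{-\frac14}\|P_Kv\|_{L^4_xL^\infty_I}+K^{\frac34}\|P_Kv\|_{L^4_IL^\infty_x}\lesssim\Lambda^5.
\]
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the supremum in $K$ of the left side. For free waves, $\mathcal M$ is bounded by the $L^2$ norm of the datum. This follows from Proposition \ref{linear} and from the Strichartz estimate $\||D|^{3/4}e^{t\px^5}f\|_{L^4_tL^\infty_x}\lesssim\|f\|_{L^2}$ of \cite{KPV1}. In $\px(v^3)$, put the highest frequency in $L^\infty_xL^2_I$ and the other two in $L^4_xL^\infty_I$. This gives
\begin{equation}\label{tri}
\|\px(v^3)\|_{L^2_{x,I}}\lesssim\sum_KK\cdot K^{-2}\cdot K^{\frac12}\mathcal M^3\lesssim\mathcal M^3.
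\end{equation}
By a continuity argument, $\mathcal M\lesssim\Lambda$ on intervals of length $c\Lambda^{-4}$. We then sum over these intervals.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
Let $d=v-R$ and $F=\cR(v)-\cR(R)$. Then
\begin{equation}\label{l2}
\frac d{dt}\|d\|_{L^2}^2=-3\int(R^2)_xd^2-2\int R_xd^3+2\int Fd.
\end{equation}
Use Bernstein's inequality at low frequencies and Lemma \ref{rough} at high frequencies. On any subinterval, this gives
\[
\|d\|_{L^4_tL^\infty_x}\lesssim N^C\|d\|_{L^\infty_tL^2_x}^{3/5}.
\]
By a continuity argument we may assume $\|d\|_{L^2}\le h^{1/2}$. Any term of size $N^C(\|d\|_{L^\infty}+\|d\|_{L^\infty}^2)\|d\|_{L^2}^2$ then contributes a bounded factor in Gronwall's lemma. This proves (a).

For (b), rescale by \eqref{scaling} so that $\theta=X+t$ and $\tau=\mu^2t$. The norms $\|d\|_{L^2}$ and $\|F\|_{L^1L^2}$ are multiplied by the same factor. The term $(R'^2)_x$ is harmless, since $B^6t_*\le1$. By Lemma \ref{train} (a), we have uniformly
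\[
3((U^\pm)^2)_x=\mu^2\Re(\beta e^{2i\theta})+O(\mu^2N^{-\delta/5}),\qquad\beta=12i\chi(y)^2e^{-6i\chi(y)^2\tau}.
\]
Here $|\beta|\le12$, and all derivatives of $\beta$ in $(x,t)$ are $O(\mu)$.

Let $\pi_0(\xi)=\chi(4(\xi+1))$ and
\[
\Omega(\xi)=2+\xi^5-(\xi+2)^5=-10(\xi+1)^2\big((\xi+1)^2+2\big).
\]
The multiplier $\pi_1=(1-\pi_0^2)/(i\Omega)$ is smooth and of order $-4$. We correct the energy by
\[
\mathcal C=\mu^2\Re\int\beta e^{2i\theta}d\,\pi_1(D)d\,dx=O(\mu^2\|d\|_{L^2}^2).
\]
We have $\cL e^{2i\theta}=e^{2i\theta}(\cL+i\Omega(D))$. The linear flow therefore contributes to $\frac d{dt}\mathcal C$ the quantity
\[
\mu^2\Re\int\beta e^{2i\theta}d\,(1-\pi_0(D)^2)d\,dx+O(\mu^3\|d\|_{L^2}^2).
\]
The term $\cL d=F-\px((3R^2+3Rd+d^2)d)$ contributes at most a constant times
\[
\mu^2(N^{-1}+\|d\|_{L^\infty}^2)\|d\|_{L^2}^2+\|F\|_{L^2}\|d\|_{L^2}.
\]
Adding \eqref{l2}, the main term of $\frac d{dt}(\|d\|_{L^2}^2+\mathcal C)$ is
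\[
-\mu^2\Re\int\beta e^{2i\theta}d\,\pi_0(D)^2d=-\mu^2\Re\int\beta e^{2i\theta}(\pi_0(D)d)^2+O(\mu^3\|d\|_{L^2}^2),
\]
where we used $\pi_0(-2-\xi)=\pi_0(\xi)$. Since $d$ is real and $\pi_0$ is supported in $\xi<0$, we have $\|\pi_0(D)d\|_{L^2}^2\le\frac12\|d\|_{L^2}^2$. The growth rate of the corrected energy is thus at most $\mu^2(6+O(N^{-\delta/5}))$. As $N^{-\delta/5}\tau_*\le1$, Gronwall's lemma gives $\|d\|_{L^2}\lesssim e^{3\tau_*}\eta=\tilde h^{-60}\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Take a dyadic number $H\sim\Lambda^{30}$, and put $\ell=H^5$ and $L=\ell^2$. We may assume that $g_2$ is supported in $x\le-5L$.

\smallskip
\noindent\textit{High frequencies.} Set
\[
e(K_0,y)=\sup_{K\ge K_0}K^2\|P_Kv\|_{L^\infty_{x\ge y}L^2_I}.
\]
We claim that, for $K_0\ge\Lambda^{22}$ and $y\ge-4L$,
\begin{equation}\label{rec}
e(8K_0,y+1)\lesssim\eta+\Lambda^{-1}e(K_0,y).
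\end{equation}
Write Duhamel's formula for $P_Kv$, with $K\ge8K_0$. The errors and $g_1$ contribute $O(\eta)$. By \eqref{nonstat}, for $t\ge0$ the kernel of $P_Ke^{t\px^5}$ is $O((Kx)^{-m})$ on $x\ge1$. Thus $g_2$ and the part of $v^3$ in $x<y$ also contribute $O(\eta)$ on $x\ge y+1$. Before making this spatial splitting, we may replace $v^3$ by $v^3-(P_{\le K/16}v)^3$. The highest frequency in this expression is at least $K/8$. Arguing as in \eqref{tri}, its part in $x\ge y$ contributes $O(K^{-1/2}\Lambda^{10}e(K_0,y))$. This proves \eqref{rec}.

Starting from Lemma \ref{rough}, a bounded number of iterations gives
\begin{equation}\label{high}
e(H/8,-3L)\lesssim\eta.
\end{equation}

\smallskip
\noindent\textit{Low frequencies.} The function $w=P_{\le H}v$ satisfies
\[
\cR(w)=P_{\le H}\cR(v)+\px\big(w^3-P_{\le H}(v^3)\big).
\]
In the last term, only products with a frequency at least $H/8$ survive. By \eqref{high}, the $L^1_IL^2_x$ norm of $\cR(w)$ is $O(\Lambda^C\eta)$ on $x\ge-2L$. It is $O(\Lambda^C)$ on the whole line.

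Let $\phi=\langle(x+L)/\ell\rangle^{-m}$, with $m$ large. Then $\|\phi w(t_0)\|_{L^2}\lesssim\eta$ and $\|\phi\cR(w)\|_{L^1_IL^2_x}\lesssim\Lambda^C\eta$. Since $\phi$ varies slowly, $\|\phi\px^nw\|_{L^2}\lesssim H^n\|\phi w\|_{L^2}$. Also $\|w\|_{L^\infty}^2\lesssim H\Lambda^2$. Integration by parts gives
\[
\frac d{dt}\|\phi w\|_{L^2}^2\lesssim\ell^{-1}(H^4+H\Lambda^2)\|\phi w\|_{L^2}^2+\|\phi\cR(w)\|_{L^2}\|\phi w\|_{L^2}.
\]
Hence $w$ is $O(\Lambda^C\eta)$ in $H^5([-L,-L+1])$, uniformly in time.

\smallskip
\noindent\textit{Conclusion.} Let $\zeta$ be a smooth step, equal to $0$ on $x\le-L$ and to $1$ on $x\ge-L+1$. Put $v_1=\zeta w$ and $v_2=P_{>H}v+(1-\zeta)w$. The preceding bounds give $\cR(v_1)=O(\Lambda^C\eta)$ in $L^1_IL^2_x$, and the last inequality of the proposition. Finally,
\[
\cR(v_2)=\cR(v)-\cR(v_1)-3\px(vv_1v_2).
\]
The function $vv_1v_2$ is the sum of $\zeta(1-\zeta)w^3$ and of products which are supported in $x\ge-L$ and contain a frequency above $H$. The first is small by the previous step. The others are estimated as in \eqref{tri}, using \eqref{high}.
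\end{proof}

\section{Proof of Theorem \ref{ill}}

\subsection{Proof of Proposition \ref{step}}
We begin with an observation. Let $g\in\cS_\Lambda(\Lambda)$ with $\Lambda\le B$. The $j$-th time derivative at $t=0$ of the formal solution with datum $g$ is a differential polynomial in $g$, and it lies in $\cS_\Lambda(\Lambda^{1+5j})$. For $j\ge1$ it is an exact derivative. The Taylor polynomial of high degree in $t$ therefore has residual $O(h^M)$ on $|t|\le B^{-99}$. It stays in $\cS_\Lambda(\Lambda)$, within $O(B^{-90})$ of $g$.

Apply this to $f^\pm$, and call $W^\pm$ the values at time $t_4$. They satisfy the assumptions of Lemma \ref{collision}. By Proposition \ref{stab} (a),
\begin{equation}\label{target}
u^\pm(t_4)=W^\pm+O(h^M).
\end{equation}
Let $a$, $W^0$ and $Y^\pm$ be given by Lemma \ref{collision}. Let $W(t)$ be the Taylor polynomial with $W(t_3)=W^0$, and put
\[
G=W+Z_2[a_2]+Z_3[a_3],\qquad R^\pm=G+U^\pm+Z_1[a].
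\]
The $j$-th packet is centered at $5k_j^4h^{-4}(3t_*-t)$. Since $15k_2^4<15k_3^4<9$, the second and third packets stay far to the left of $x_*$. Lemma \ref{packet} then shows that the products of any two of the five summands of $R^\pm$ are negligible on $[0,t_1]$. Thus $R^\pm$ is an $O(h^M)$-solution there. In the same way, $G+U^\pm+J^\pm$ is an $O(h^{64})$-solution on $[t_1,t_2]$, and $G+Z_1[a^\pm]$ is an $O(h^M)$-solution on $[t_2,t_3]$.

Define
\[
\tilde f^-=\Pi_{\tilde b}R^-(0),\qquad\tilde f^+=\tilde f^-+\tilde h^{60}\px\Pi_{\tilde b}\tilde\psi.
\]
This pair is admissible at scale $\tilde b$. Up to negligible errors, $R^\pm(0)$ is located in $|x|\lesssim h^{-4}$ and $|\xi|\lesssim h^{-1}$. Hence $\tilde f^\pm-R^\pm(0)$ is negligible. It also follows that $\|\tilde f^--f^-\|_{H^s}\lesssim B^{-90}+N^{-\delta}+h$, which is less than $b^{-1}$.

Now let $v$ be as in the statement. We follow it in time.

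\smallskip
\noindent\textit{On $[t_0,t_1]$.} Proposition \ref{stab} (b), applied to $\tilde u^\pm$, gives $\|(\tilde u^\pm-R^\pm)(t_0)\|_{L^2}\le\tilde\varepsilon$. Applied to $v$, it then gives
\[
\|(v-R^\pm)(t_1)\|_{L^2}\lesssim\tilde h^{-60}\tilde\varepsilon=\tilde B^{-\frac14}\le h^{100}.
\]

\smallskip
\noindent\textit{On $[t_1,t_2]$.} By Lemma \ref{probe} and Proposition \ref{stab} (a),
\[
v(t_2)=U^\pm(t_2)+(G+Z_1[a^\pm])(t_2)+O(h^{64}).
\]
The second summand is negligible on $X\ge-h^{-3}$. Apply Proposition \ref{split} in the variable $X$, with $\Lambda=N^5$ and $g_1=U^\pm(t_2)$, and keep $v^\sharp=v_2$. This is an $h^{63}$-solution on $[t_2,1]$. It equals $v$ for $|x|\le1$, and $v^\sharp(t_2)=(G+Z_1[a^\pm])(t_2)+O(h^{63})$.

\smallskip
\noindent\textit{On $[t_2,t_4]$.} We use Proposition \ref{stab} (a) on $[t_2,t_3]$, then Lemma \ref{collision} (a), and then Proposition \ref{stab} (a) on $[t_3,t_4]$. This gives
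\[
v^\sharp(t_4)=Y^\pm(t_4)+O(h^{60}B^{-\frac12}).
\]
By Lemma \ref{collision} (b), Proposition \ref{split} applies to $v^\sharp$ at time $t_4$, with $\Lambda=b$ and $g_1=W^\pm$. This time we keep $v^\flat=v_1$. All errors are $O(b^{C_1}h^{60}B^{-1/2})=o(\varepsilon)$. In view of \eqref{target}, the proof is complete.\qed

\subsection{Iteration}
We may assume $T\le1$. Fix a real function $f\in\cS(\R)$ and a nonzero real function $\psi\in C_c^\infty(-1,1)$. Linearize the equation around the solution with datum $f$, and let $\dot u$ be the linearized solution with datum $\px\psi$. There is $\varphi\in C_c^\infty((-1,1)\times(0,T))$ with $\iint\dot u\varphi=3$.

Let $b_1$ be large and put $b_{j+1}=\tilde b_j$. We attach the index $j$ to the corresponding quantities. Define $f_1^\pm$ by \eqref{adm} at scale $b_1$. The estimate \eqref{tri} constructs the flow on $L^2$ by a contraction argument, so this flow is $C^1$. For large $b_1$ we thus have
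\begin{equation}\label{first}
\iint(u_1^+-u_1^-)\varphi\ge2h_1^{60},
\end{equation}
and $\varphi$ is supported in $t>t_{4,1}$.

Proposition \ref{step} provides admissible pairs $f_j^\pm$ at all the scales $b_j$. Both sequences converge in $H^s$ to the same limit $u_0$. Moreover $u_0\to f$ in $H^s$ as $b_1\to\infty$, so these limits form a dense set.

Fix $j\ge2$ and a sign. Apply Proposition \ref{step} at scale $b_{j-1}$ to $v=u_j^\pm$. Apply it at scale $b_{j-2}$ to the resulting $v^\flat$, and continue down to $b_1$. We obtain an $\varepsilon_1$-solution on $[t_{4,1},1]$ which starts within $\varepsilon_1$ of $u_1^\pm$. The functions $u_1^\pm$ are bounded in $L^\infty([0,1];H^2)$, uniformly in $b_1$. Proposition \ref{stab} (a) therefore gives
\[
\|u_j^\pm-u_1^\pm\|_{L^2([-1,1]\times[t_{4,1},1])}\lesssim_f\sum_{i\ge1}\varepsilon_i\lesssim h_1^{60}B_1^{-\frac14},
\]
uniformly in $j$. Together with \eqref{first}, this shows that $\iint(u_j^+-u_j^-)\varphi\ge h_1^{60}$ for every $j$, once $b_1$ is large enough.\qed

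\begin{thebibliography}{99}

\bibitem{BF} T. B. Benjamin and J. E. Feir, \emph{The disintegration of wave trains on deep water. Part 1}, J. Fluid Mech. \textbf{27} (1967), 417--430.

\bibitem{Be} D. J. Benney, \emph{A general theory for interactions between short and long waves}, Stud. Appl. Math. \textbf{56} (1977), 81--94.

\bibitem{BKV} B. Bringmann, R. Killip and M. Vi\c san, \emph{Global well-posedness for the fifth-order KdV equation in $H^{-1}(\R)$}, Ann. PDE \textbf{7} (2021), Paper 21.

\bibitem{CDS} R. Carles, E. Dumas and C. Sparber, \emph{Geometric optics and instability for NLS and Davey--Stewartson models}, J. Eur. Math. Soc. \textbf{14} (2012), 1885--1921.

\bibitem{Ca} D. Carneiro, \emph{Local well-posedness for the fifth-order KdV equation in Fourier--Lebesgue spaces}, preprint (2026), arXiv:2612.44677.

\bibitem{CLMW} W. Chen, J. Li, C. Miao and J. Wu, \emph{Low regularity solutions of two fifth-order KdV type equations}, J. Anal. Math. \textbf{107} (2009), 221--238.

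\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations}, Amer. J. Math. \textbf{125} (2003), 1235--1293.

\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, preprint (2025).

\bibitem{Gre} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. \textbf{53} (2000), 1067--1091.

\bibitem{Gr} A. Gr\"unrock, \emph{On the hierarchies of higher order mKdV and KdV equations}, Cent. Eur. J. Math. \textbf{8} (2010), 500--536.

\bibitem{GKK} Z. Guo, C. Kwak and S. Kwon, \emph{Rough solutions of the fifth-order KdV equations}, J. Funct. Anal. \textbf{265} (2013), 2791--2829.

\bibitem{HIKK} S. Herr, A. D. Ionescu, C. E. Kenig and H. Koch, \emph{A para-differential renormalization technique for nonlinear dispersive equations}, Comm. Partial Differential Equations \textbf{35} (2010), 1827--1875.

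\bibitem{IT} M. Ifrim and D. Tataru, \emph{Well-posedness and dispersive decay of small data solutions for the Benjamin--Ono equation}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019), 297--335.

\bibitem{IK} A. D. Ionescu and C. E. Kenig, \emph{Global well-posedness of the Benjamin--Ono equation in low-regularity spaces}, J. Amer. Math. Soc. \textbf{20} (2007), 753--798.

\bibitem{Ka} T. Kato, \emph{Well-posedness for the fifth order KdV equation}, Funkcial. Ekvac. \textbf{55} (2012), 17--53.

\bibitem{KP} C. E. Kenig and D. Pilod, \emph{Well-posedness for the fifth-order KdV equation in the energy space}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2551--2612.

\bibitem{KPV1} C. E. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. \textbf{40} (1991), 33--69.

\bibitem{KPV2} C. E. Kenig, G. Ponce and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. \textbf{46} (1993), 527--620.

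\bibitem{KV} R. Killip and M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. \textbf{190} (2019), 249--305.

\bibitem{KT} H. Koch and N. Tzvetkov, \emph{On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003), no. 26, 1449--1464.

\bibitem{Kw} S. Kwon, \emph{On the fifth order KdV equation: local well-posedness and lack of uniform continuity of the solution map}, J. Differential Equations \textbf{245} (2008), 2627--2659.

\bibitem{Lo} E. N. Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus \textbf{21} (1969), 289--307.

\bibitem{Ol} P. J. Olver, \emph{Hamiltonian and non-Hamiltonian models for water waves}, Lecture Notes in Physics \textbf{195}, Springer, 1984, 273--290.

\bibitem{Pi} D. Pilod, \emph{On the Cauchy problem for higher-order nonlinear dispersive equations}, J. Differential Equations \textbf{245} (2008), 2055--2077.

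\bibitem{Po} G. Ponce, \emph{Lax pairs and higher order models for water waves}, J. Differential Equations \textbf{102} (1993), 360--381.

\bibitem{Sha} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 685--696.

\bibitem{Sh} W. Shin, \emph{Nonlinear smoothing for the periodic dispersion generalized Benjamin--Ono equations with polynomial nonlinearity}, preprint (2024), arXiv:2410.13151.

\bibitem{Ta} T. Tao, \emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. \textbf{1} (2004), 27--49.

\end{thebibliography}

\end{document}
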